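\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb,esint}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{wide, labelindent=0pt,label={\upshape(\roman*)}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Ho}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dive}{div}

\title{Gradient estimates for the horizontal $p$-Laplacian and its heat flow in arbitrary step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove gradient estimates for the horizontal $p$-Laplacian and for its heat flow on an arbitrary sub-Riemannian manifold, for every $1<p<\infty$. There is no restriction on the step, and no equiregularity or group structure is assumed. Locally bounded solutions of the horizontal $p$-heat equation are shown to have a locally H\"older continuous horizontal gradient. In particular, the $p$-harmonic functions of any family of H\"ormander vector fields are $C^{1,\alpha}$, a fact previously known for general $p$ in step two. We also determine the exponent: every $\alpha<1$ below the optimal Euclidean exponent is admissible, and this is sharp on every Carnot group. The proofs rest on Liouville theorems which replace the coercive vertical term of the generalized curvature dimension inequality. Applications include Cheng--Yau estimates, the explicit optimal exponent in rank two, and Bakry--\'Emery type and regularization estimates for the nonlinear heat flow.
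\end{abstract}

\section{Introduction}

The regularity theory of a diffusion equation usually starts from a gradient bound, and the usual source of such a bound is Bochner's formula. When the diffusion takes place only along a bracket generating distribution, the formula contains derivatives in the missing directions, and these have to be recovered from brackets. This is well understood when one bracket suffices.

The aim of this paper is to prove gradient estimates when any number of brackets is needed. We do so for nonlinear degenerate equations, for which heat kernel methods are not available.

\subsection{Geometric setting}

Let $M$ be a manifold with a smooth positive measure $\mu$ and a bracket generating distribution $\Ho$ carrying a metric. The horizontal distribution of a foliated Riemannian manifold, as considered by Baudoin and Yang \cite{BY}, is an example. For $1<p<\infty$ we study the equation
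\begin{equation}\label{eq:main}
\partial_tu=\Delta_{\Ho,p}u:=\dive_\mu\bigl(|\nabla_\Ho u|^{p-2}\nabla_\Ho u\bigr).
\end{equation}
Its stationary solutions are the $p$-harmonic functions, and for $p=2$ it is the horizontal heat equation. We do not require that:
\begin{itemize}
\item $\Ho$ has step two, or is equiregular, or has an integrable complement;
\item $p$ is close to $2$.
\end{itemize}
Arbitrary families of H\"ormander vector fields, possibly linearly dependent, are also allowed.

\subsection{Gradient estimates beyond step two}

Extending the work of Baudoin and Garofalo \cite{BG}, Baudoin and Yang prove under tensor bounds that for all $\nu>0$
\[
\Gamma_2^\Ho(f)+\nu\Gamma_2^\V(f)\ge\frac1N(\Delta_\Ho f)^2+\Bigl(\rho_1-\frac\kappa\nu\Bigr)|\nabla_\Ho f|^2+(\rho_2-\rho_3\nu-\rho_4\nu^2)|\nabla_\V f|^2 .
\]
When $\rho_2>0$ they deduce that $\|\nabla_\Ho P_tf\|_\infty\le Ct^{-1/2}\|f\|_\infty$ for small $t$. They also show that $\rho_2>0$ forces $\Ho$ to have step two \cite[Section 3.3]{BY}: this term expresses that vertical derivatives are entries of the horizontal Hessian. For the linear equation, other methods reach higher step; see \cite{Me} and the recent preprint \cite{LY}.

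For $p\ne2$ the same restriction has been the main obstacle. Harnack inequalities and H\"older continuity of solutions are known in every step \cite{CDG,ACCN}. For the gradient, the closest results known to us are the following. On the Heisenberg group, $C^{1,\alpha}$ regularity of $p$-harmonic functions is due to Zhong \cite{Zh} and Mukherjee and Zhong \cite{MZ}, after the partial results \cite{MM,MZZ}. It was extended to contact manifolds in \cite{CCLO}, and to vector fields of step two by Citti and Mukherjee \cite{CM}. These proofs again bound vertical derivatives by the horizontal Hessian. On Carnot groups of higher step, Capogna \cite{Ca} treated non-degenerate equations of quadratic growth, and Domokos \cite{Do} obtained results for restricted ranges of $p$. For the evolution equation \eqref{eq:main}, Capogna, Citti and Zhong \cite{CCZ} proved a gradient bound on the Heisenberg group for $2\le p\le4$.

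\subsection{Main results}

Our first result, Theorem \ref{thm:A}, is that \emph{for every $1<p<\infty$ and in every step, a locally bounded solution of \eqref{eq:main} has a locally H\"older continuous horizontal gradient}. If the oscillation of $u$ on $B(x,\rho)\times(t-\tau,t+\tau)$ is at most $\omega$ and $\rho$ is small, then
\begin{equation}\label{eq:intro}
|\nabla_\Ho u|(x,t)\le C\Bigl(\frac\omega\rho+\Bigl(\frac{\omega^2}\tau\Bigr)^{1/p}\Bigr).
\end{equation}
This is the sub-Riemannian version, for scalar equations, of the theorem of DiBenedetto and Friedman \cite{DF}.

Our second result, Theorem \ref{thm:B}, is that \emph{the brackets cause no loss in the H\"older exponent}. Let $n$ be the rank of $\Ho$, and let $\alpha_*(n,p)\le1$ be the optimal exponent in the interior $C^{1,\alpha}$ estimate for $p$-harmonic functions in $\R^n$. Then $p$-harmonic functions on $M$ have an $\alpha$-H\"older horizontal gradient for every $\alpha<\alpha_*(n,p)$. To our knowledge both theorems are new already on the Heisenberg group.

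In place of the condition $\rho_2>0$ we use a Liouville theorem: an entire solution on a Carnot group with uniformly bounded local oscillation is affine. To prove it, we take the difference $w$ between a solution and a central translate. The averages of $w$ along the center tend to zero, so each point of a superlevel set of $w$ carries a definite amount of energy nearby. The energy inequality then shows that, in a cylinder of radius $R$, raising the level divides the size of the superlevel set by a multiple of $R$. A bounded number of repetitions defeats the polynomial volume growth. This argument is the same in every step and for every $p$.

Several other ingredients come from earlier work. Central difference quotients and descent through the layers were used by Capogna \cite{Ca}, and a linear ancestor of our Liouville theorems is Margulis' theorem \cite{Mar}. The use of Liouville theorems to prove H\"older estimates follows Simon \cite{Si}. Linearization near an affine function is the method of \cite{DM,Sa}. A dichotomy between small slope and flatness was used to prove Lipschitz bounds by De Silva and Savin \cite{DS}. Intrinsic scaling, and the alternative between a degenerate and a non-degenerate regime, are from \cite{DF,DiB}.

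\subsection{Applications}

\begin{enumerate}
\item \textbf{Cheng--Yau estimate.} A positive $p$-harmonic function in a small ball $B(x,\rho)$ satisfies $|\nabla_\Ho\log u|(x)\le C/\rho$.
\item \textbf{Optimal regularity in rank two.} If $\Ho$ has rank two, $p$-harmonic functions are $C^{1,\alpha}$ for every
\[
\alpha<\min\Bigl\{1,\frac{p+\sqrt{p^2+12p-12}}{6(p-1)}\Bigr\}.
\]
For $p>2$ this is sharp on the first Heisenberg group and on the Engel group.
\item \textbf{Gradient bounds for the nonlinear heat flow.} On every Carnot group, the flow of \eqref{eq:main} started at $f$ satisfies
\[
\|\nabla_\Ho u(t)\|_\infty\le C\|\nabla_\Ho f\|_\infty,\qquad
\|\nabla_\Ho u(t)\|_\infty\le Ct^{-1/p}\|f\|_\infty^{2/p}.
\]
Corresponding estimates hold on every compact sub-Riemannian manifold.
\end{enumerate}

\subsection{Structure of the paper}

Section 2 sets up the equation, its rescalings and a compactness result. Section 3 contains the Liouville theorems. The gradient estimates are proved in Section 4 and applied in Section 5. Section 6 records the limits of the method.

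\medskip
\noindent\textbf{Notations:}
\begin{itemize}
\item $\osc$ is the essential oscillation, $\fint$ is an average, and $p'=p/(p-1)$.
\item $a\asymp b$ means $C^{-1}b\le a\le Cb$. Constants may always depend on $p$.
\item $A(\xi)=|\xi|^{p-2}\xi$ for $\xi\in\R^n$.
\end{itemize}

\section{Preliminaries}

\subsection{Setup and assumptions}

Our main statements are local. We therefore fix smooth vector fields $X=(X_1,\dots,X_n)$ on a connected manifold $M$ whose iterated brackets span every tangent space, and we identify $\nabla_\Ho u$ with $Xu=(X_1u,\dots,X_nu)$. For a distribution, $X$ is a local orthonormal frame.

Let $d$ be the Carnot--Carath\'eodory distance and $B(x,r)$ its balls. On $M\times\R$ we use the distance
\[
D\bigl((x,t),(x',t')\bigr)=\max\{d(x,x'),|t-t'|^{1/2}\}.
\]
Its balls are the cylinders $Q_r(z)=B(x,r)\times(t-r^2,t+r^2)$, where $z=(x,t)$.

We use the following classical facts \cite{NSW,Je,HK}. For balls $B=B(x,r)$ of small radius centered in a compact set, $\mu$ is doubling and
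\begin{equation}\label{eq:PS}
\fint_B\Bigl|f-\fint_Bf\Bigr|\le Cr\fint_B|Xf|,\qquad
\Bigl(\fint_B|g|^\kappa\Bigr)^{1/\kappa}\le Cr\fint_B|Xg|.
\end{equation}
Here $g$ is compactly supported in $B$, and $\kappa>1$ and $C$ are uniform.

\begin{example}[Carnot groups]
Let $\G$ be a Carnot group with Lie algebra $V_1\oplus\dots\oplus V_s$ and identity $e$, and let $Y=(Y_1,\dots,Y_n)$ be a left-invariant basis of $V_1$. We use exponential coordinates and Lebesgue measure. We write $\delta_r$ for the dilations and $\pi:\G\to\R^n$ for the projection to the first layer. Balls and cylinders centered at the origin are denoted by $B_r$ and $Q_r$. One has $|B_r|=cr^{\mathsf Q}$, where $\mathsf Q$ is the homogeneous dimension, and \eqref{eq:PS} holds for all balls. Put $\ell_\xi=\langle\xi,\pi\rangle$, so that $Y\ell_\xi=\xi$. The functions $c+\ell_\xi$, with $c$ and $\xi$ constant, are called \emph{affine}.
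\end{example}

\subsection{Horizontal $p$-Laplacian and weak solutions}

A \emph{solution} is a function $u\in L^\infty_{\rm loc}$ with $Xu\in L^p_{\rm loc}$ which satisfies \eqref{eq:main} in the sense of distributions. Weakly $p$-harmonic functions are locally bounded \cite{CDG}, so they are stationary solutions.

We recall the elementary inequalities
\begin{equation}\label{eq:A}
\begin{aligned}
|A(\xi)-A(\xi')|&\asymp(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|,\\
\langle A(\xi)-A(\xi'),\xi-\xi'\rangle&\asymp(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2.
\end{aligned}
\end{equation}
The second one implies, for every $\eps>0$,
\begin{equation}\label{eq:mono}
|\xi-\xi'|^p\le\eps(|\xi|+|\xi'|)^p+C_\eps\langle A(\xi)-A(\xi'),\xi-\xi'\rangle .
\end{equation}

\paragraph{Intrinsic scaling.} Fix $z=(x_0,t_0)$. If $u$ is a solution, then so are $c\pm u$ and, for $\lambda>0$,
\[
u^\lambda(x,t)=\lambda^{-1}u\bigl(x,t_0+\lambda^{2-p}(t-t_0)\bigr).
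\]
The cylinder $Q_r(z)$ for $u^\lambda$ corresponds for $u$ to
\[
Q_r^\lambda(z)=B(x_0,r)\times(t_0-\lambda^{2-p}r^2,t_0+\lambda^{2-p}r^2).
\]

\begin{remark}\label{rem:scaling}
Suppose that $\osc u\le\omega$ on $B(x_0,\rho)\times(t_0-\tau,t_0+\tau)$, with $\omega>0$. Given $\delta>0$, put
\[
\lambda=\max\Bigl\{\frac\omega{\delta\rho},\Bigl(\frac{\omega^2}{\delta^2\tau}\Bigr)^{1/p}\Bigr\},\qquad r=\frac\omega{\delta\lambda}.
\]
Then $r\le\rho$ and $\lambda^{2-p}r^2\le\tau$, so $\osc_{Q_r(z)}u^\lambda\le\delta r$. If $\delta$ is fixed and $\omega\asymp\rho\asymp\sqrt\tau$, then $\lambda\asymp1$ and $r\asymp\rho$.
\end{remark}

\paragraph{Energy identity.} In coordinates, put $\dive_X\sigma=\dive(\sum_i\sigma_iX_i)$, with respect to Lebesgue measure. Suppose that $v\in L^\infty_{\rm loc}$, $Xv\in L^p_{\rm loc}$, and $\partial_tv=\dive_X\sigma+f$ with $\sigma,f\in L^{p'}_{\rm loc}$. Then $v$ is continuous in time with values in $L^2_{\rm loc}$, and
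\begin{multline}\label{eq:energy}
\Bigl[\int\eta F(v)\Bigr]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int\eta F''(v)\langle\sigma,Xv\rangle\\
=\int_{t_1}^{t_2}\!\!\int F(v)\partial_t\eta+F'(v)\bigl(\eta f-\langle\sigma,X\eta\rangle\bigr).
\end{multline}
Here $\eta$ is $C^1$ with compact support in space, and $F'$ is continuous and piecewise $C^1$. As in the Euclidean case, one mollifies in time and tests with $\eta F'(v)$. This test function is admissible by Friedrichs' density lemma.

\subsection{Lifting and rescaling}\label{sec:lift}

Equation \eqref{eq:main} has the form
\begin{equation}\label{eq:beta}
\partial_tu=\sum_i(X_i+\beta_i)A_i(Xu)
\end{equation}
with smooth coefficients $\beta_i$. By the theorem of Rothschild and Stein \cite{RS}, one can locally add variables and lift the $X_i$ to vector fields which are free up to some step $s$, and whose brackets of length at most $s$ span the tangent space. A solution of \eqref{eq:beta}, viewed as a function independent of the new variables, solves the lifted equation and has the same horizontal gradient. Horizontal curves lift with the same length, so small lifted balls project onto balls of the same radius. It therefore suffices to prove the estimates of Section 4 for \eqref{eq:beta} with free vector fields, and we make this assumption there.

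For free vector fields there are a Carnot group $\G$ of rank $n$ and exponential charts $\Theta_x$, defined near $e\in\G$, with $\Theta_x(e)=x$. Put $\Theta_{x,r}=\Theta_x\circ\delta_r$ and $X^{x,r}=\Theta_{x,r}^*(rX)$. The following hold as $r\to0$, uniformly on bounded subsets of $\G$ and for $x$ in a compact set \cite{RS,Bel,Jean}:
\begin{equation}\label{eq:approx}
X^{x,r}=Y+O(r)\ \text{ in }C^1,\qquad r^{-1}d(\Theta_{x,r}y,\Theta_{x,r}y')\to d(y,y').
\end{equation}
The pull-back of the measure is comparable to $r^{\mathsf Q}dy$. In particular, for small $r$,
\begin{equation}\label{eq:box}
B(x,r/2)\subset\Theta_{x,r}(B_1)\subset B(x,2r).
\end{equation}
From now on base points lie in a fixed compact set.

For $z=(x,t_0)$ define $u_{z,r}(y,t)=r^{-1}u(\Theta_{x,r}y,t_0+r^2t)$. The gradient $X^{x,r}u_{z,r}$ is the pull-back of $Xu$. The function $v=u_{z,r}$ solves
\begin{equation}\label{eq:rescaled}
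\partial_tv=\dive_XA(Xv)+\langle b,A(Xv)\rangle,
\end{equation}
where now $X=X^{x,r}$ and $b=O(r)$. We call $(X,b)$ a \emph{rescaled structure of size $r$}. The pair $(Y,0)$ on an arbitrary Carnot group counts as a rescaled structure of size $0$. Doubling and \eqref{eq:PS} are scale invariant. On a given bounded set they therefore hold uniformly for all rescaled structures of small size.

\subsection{Compactness}

In this subsection $(X^j,b^j)$ are rescaled structures on $\G$ whose sizes tend to $0$. We write $S_\delta$ for Euclidean mollification in the space variable.

\begin{lemma}\label{lem:moll}
\begin{enumerate}
\item Let $\Omega\Subset\Omega'\Subset\G$ be open and $\eps>0$. For small $\delta$ and large $j$,
\[
\int_\Omega\Psi(|f-S_\delta f|)\le\eps\int_{\Omega'}\Psi(|X^jf|)
\]
for every $f$ and every convex increasing $\Psi$ with $\Psi(0)=0$.
\item Let $v_j$ and $X^jv_j$ be bounded in $L^1_{\rm loc}(U)$, where $U\subset\G\times\R$ is open. Suppose that $\partial_tv_j=\dive_{X^j}\sigma_j+f_j$, with $\sigma_j,f_j$ bounded in $L^q_{\rm loc}(U)$ for some $q>1$. Then along a subsequence $v_j\to v$ in $L^1_{\rm loc}$, and $S_\delta v_j\to S_\delta v$ locally uniformly for each $\delta$.
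\end{enumerate}
\end{lemma}

\begin{proof}
Let $d_j$ and $B_j$ be the rescaled distances and balls. For small $\varrho$ consider the averaging operator
\[
Tg(y)=\sum_{k\ge1}2^{-k}\fint_{B_j(y,2^{2-k}\varrho)}g .
\]
By doubling it is bounded on $L^1$, uniformly in $\varrho$ and $j$. Telescoping the Poincar\'e inequality gives
\[
|f(y)-f(y')|\le C\varrho\bigl(T|X^jf|(y)+T|X^jf|(y')\bigr)
\]
at Lebesgue points with $d_j(y,y')\le\varrho$. By \eqref{eq:approx}, this condition holds when $|y-y'|\le\delta$, with $\delta$ small and $j$ large. If $2C\varrho\le1$, Jensen's inequality gives (i) with constant $C'\varrho$.

For (ii), the equation bounds the time derivatives of $S_\delta v_j$ and of its spatial gradient locally in $L^q_tL^\infty_y$. Hence $S_\delta v_j$ is locally bounded and equicontinuous. We conclude by (i) with $\Psi(t)=t$ and a diagonal argument.
\end{proof}

The next lemma is De Giorgi's iteration.

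\begin{lemma}\label{lem:DG}
Let $U'\Subset U\Subset\G\times\R$ be open and let $L,\delta>0$. There is $\nu>0$ with the following property. If $v$ solves \eqref{eq:rescaled} in $U$ for a structure of small size, $|v|\le L$, $|k|\le L$ and $|\{v>k\}|\le\nu$, then $v\le k+\delta$ in $U'$.
\end{lemma}

\begin{proof}
Write $v_k=(v-k)_+$. For a cutoff function $\zeta$, the identity \eqref{eq:energy} with $\eta=\zeta^p$ and Young's inequality give
\begin{equation}\label{eq:cacc}
\sup_t\int\zeta^pv_k^2+\iint\zeta^p|Xv_k|^p\le C\iint_{\operatorname{supp}\zeta}v_k^2|\partial_t\zeta|+v_k^p(1+|X\zeta|)^p .
\end{equation}
Choose open sets $U=U_0\supset U_1\supset\dots\supset U'$ and cutoffs $\zeta_i$ supported in $U_i$, equal to $1$ on $U_{i+1}$, with first derivatives bounded by $C2^i$. Put
\[
k_i=k+\delta(1-2^{-i}),\qquad a_i=|\{v>k_i\}\cap U_i|,\qquad g_i=\zeta_i^pv_{k_i}^2 .
\]
By \eqref{eq:cacc}, both $\sup_t\int g_i$ and $\iint|Xg_i|$ are at most $C^{i+1}a_i$. Let $\gamma=1-1/\kappa$. H\"older's inequality and the Sobolev inequality in \eqref{eq:PS} give
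\[
\iint g_i^{1+\gamma}\le C\Bigl(\sup_t\int g_i\Bigr)^\gamma\iint|Xg_i| .
\]
Since $g_i\ge\delta^24^{-i-1}$ on $\{v>k_{i+1}\}\cap U_{i+1}$, we obtain $a_{i+1}\le C^{i+1}a_i^{1+\gamma}$. Thus $a_i\to0$ if $a_0$ is small.
\end{proof}

\begin{proposition}\label{prop:compact}
Let $U\subset\G\times\R$ be open. Let $v_j$ be solutions for $(X^j,b^j)$ which, on each compact subset of $U$, are defined and uniformly bounded for large $j$. Along a subsequence, $v_j\to v$ and $X^jv_j\to Yv$ in $L^p_{\rm loc}(U)$, where $v$ is a solution for $(Y,0)$. If $v$ is continuous, then $v_j\to v$ in $L^\infty_{\rm loc}(U)$.
\end{proposition}

\begin{proof}
By \eqref{eq:cacc}, $X^jv_j$ is bounded in $L^p_{\rm loc}$. By Lemma \ref{lem:moll} we may assume that $v_j\to v$ in $L^q_{\rm loc}$ for all $q<\infty$. We may also assume that $X^jv_j\rightharpoonup Yv$ in $L^p_{\rm loc}$ and $A(X^jv_j)\rightharpoonup\sigma$ in $L^{p'}_{\rm loc}$. Then $\partial_tv=\dive_Y\sigma$.

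Let $\eta\ge0$ be a test function. Apply \eqref{eq:energy} with $F(v)=v^2/2$ to $v_j$ and to $v$. The right-hand sides converge, so
\[
\iint\eta\langle A(X^jv_j),X^jv_j\rangle\to\iint\eta\langle\sigma,Yv\rangle .
\]
Hence $\iint\eta\langle A(X^jv_j)-A(Yv),X^jv_j-Yv\rangle\to0$. By \eqref{eq:mono} the gradients converge strongly, and $\sigma=A(Yv)$.

Suppose that $v$ is continuous. Let $|v-v(z)|<\delta$ on a small neighborhood of a point $z$. There, the measure of $\{|v_j-v(z)|>2\delta\}$ tends to $0$. Lemma \ref{lem:DG}, applied to $\pm v_j$, gives $|v_j-v(z)|\le3\delta$ on a fixed smaller neighborhood for large $j$.
\end{proof}

\section{Liouville theorems on Carnot groups}

In this section $\G$ is any Carnot group, of rank $n$ and step $s$. Let $\alpha_*(n,p)$ be the supremum of the numbers $\alpha\in(0,1)$ such that every $p$-harmonic function on $\R^n$ which is $O(|y|^{1+\alpha})$ at infinity is affine. It is positive by the Euclidean $C^{1,\alpha}$ estimate. The case $M=\R^n$ of Theorem \ref{thm:B} will show that it is the optimal exponent in that estimate.

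\begin{theorem}\label{thm:L1}
Let $u$ be a solution on $\G\times\R$ such that $\sup_z\osc_{Q_r(z)}u<\infty$ for some $r>0$. Then $u$ is affine and independent of time.
\end{theorem}

\begin{theorem}\label{thm:L2}
Let $0<\alpha<\alpha_*(n,p)$. Let $u$ be $p$-harmonic on $\G$, with $Yu$ continuous and
\[
|Yu(y)-Yu(y')|\le C(1+d(y,y'))^\alpha\qquad\text{for all }y,y'\in\G .
\]
Then $u$ is affine.
\end{theorem}

We use three known results.
\begin{itemize}
\item[(H1)] Non-negative $p$-harmonic functions satisfy the scale invariant Harnack inequality on small balls \cite{CDG}. By dilation, bounded $p$-harmonic functions on $\G$ are constant.
\item[(H2)] If $p\ge2$, a non-negative solution on $\G\times\R$ is continuous. Whenever $u_0=u(y_0,t_0)>0$ and $r>0$, it satisfies $u_0\le C\inf_{B(y_0,r)}u(\cdot,t_0+cu_0^{2-p}r^p)$, with $c,C>0$ depending on $\G$ and $p$ \cite{ACCN}.
\item[(E)] For $\G=\R^n$, solutions in $Q_1$ with $\osc u\le L$ have gradients bounded in $C^\alpha(Q_{1/2})$, with $\alpha>0$ and the bound depending only on $n,p,L$. See \cite{DF} and \cite[Chapters VIII and IX]{DiB}; the whole range $1<p<\infty$ is also covered by \cite{IJS} together with \cite{JLM}.
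\end{itemize}

\subsection{Bounded solutions}

We begin with two lemmas. For $p<2$ the first one uses the homogeneity argument of B\'enilan and Crandall \cite{BC}.

\begin{lemma}\label{lem:bounded}
A bounded solution on $\G\times\R$ is constant.
\end{lemma}

\begin{proof}
Normalize so that $\inf u=0$ and $\sup u=\omega$.

Let $p\ge2$ and suppose that $\omega>0$. After possibly replacing $u$ by $\omega-u$, there are times $t_j\to-\infty$ with $u(e,t_j)\ge\omega/2$. Given $t$, apply (H2) at $(e,t_j)$, with the radius chosen so that the later time equals $t$. These radii tend to infinity. Hence $u(\cdot,t)\ge\omega/(2C)$ for every $t$, which contradicts $\inf u=0$.

Let $p<2$. We first show that two bounded solutions with $u_1\le u_2$ at time $t_0$ remain ordered. Put $w=u_1-u_2$ and $\sigma=A(Yu_1)-A(Yu_2)$. By \eqref{eq:A}, $|\sigma|^{p'}\le C\langle\sigma,Yw\rangle$. Choose $q\ge2$ with $k:=pq/(2-p)>\mathsf Q$. Let $\zeta$ be a cutoff equal to $1$ on $B_R$, supported in $B_{2R}$, with $|Y\zeta|\le C/R$. The identity \eqref{eq:energy} and two applications of Young's inequality give
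\[
\frac d{dt}\int\zeta^kw_+^q\le CR^{-p}\int_{B_{2R}}\zeta^{k-p}w_+^{q-2+p}\le\int\zeta^kw_+^q+CR^{\mathsf Q-k}.
\]
Gronwall's lemma and $R\to\infty$ show that $w\le0$ for $t\ge t_0$.

Now fix $t_0<t'<t$, and define $\lambda>1$ by $\lambda^{2-p}=(t-t_0)/(t'-t_0)$. The solution $u^{1/\lambda}$, scaled about the time $t_0$, equals $\lambda u\ge u$ at that time. Therefore $u(\cdot,t)\le\lambda u(\cdot,t')$. Letting $t_0\to-\infty$ shows that $u$ is non-increasing in time. The same holds for $\omega-u$. So $u$ is stationary, and it is constant by (H1).
\end{proof}

\begin{lemma}\label{lem:cont}
For all $L,\eps>0$ there is $r>0$ such that every solution in $Q_1\subset\G\times\R$ with $\osc_{Q_1}u\le L$ satisfies $\osc_{Q_r}u\le\eps$.
\end{lemma}

\begin{proof}
Otherwise there are such solutions $u_j$, and $r_j\to0$, for which the functions $u_j(\delta_{r_j}y,r_j^pt)$ have oscillation greater than $\eps$ on $Q_1$. These functions are again solutions. After subtracting constants, a subsequence converges to a bounded solution on $\G\times\R$, which is constant. By Proposition \ref{prop:compact} the convergence is locally uniform, a contradiction.
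\end{proof}

\subsection{Invariance under the last layer}

\begin{proof}[Proof of Theorem \ref{thm:L1}]
By chaining, $\osc_{Q_R(z)}u\le C_R$ for all $z$ and $R$. Chaining along geodesics and \eqref{eq:cacc} give
\begin{equation}\label{eq:unif}
|u(y,t)-u(y',t)|\le C(1+d(y,y')),\qquad\iint_{Q_R(z)}|Yu|^p\le C_R .
\end{equation}
Here we use the uniformly continuous representative of $u$ provided by Lemma \ref{lem:cont}. We argue by induction on $s$.

Let $s=1$ and $R\ge1$. By \eqref{eq:unif}, $\fint_{Q_R}|Yu|^p\le C$. Test the equation with a smooth probability density at scale $R$. This shows that the corresponding spatial mean of $u$ varies by at most $CR$ over $(-R^2,R^2)$. Hence $\osc_{Q_R}u\le CR$. Apply (E) to $R^{-1}u(Ry,R^2t)$ and let $R\to\infty$. We find that $Yu$ is constant, and then $\partial_tu=0$.

Let $s\ge2$ and $g\in\exp V_s$. Since $g$ is central, $u_g(y,t)=u(yg,t)$ is a solution. Put
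\[
w=u_g-u,\qquad\sigma=A(Yu_g)-A(Yu),\qquad\mathcal E=\langle\sigma,Yw\rangle\ge0 .
\]
The function $w$ is bounded and uniformly continuous, and $\partial_tw=\dive_Y\sigma$. Suppose that $m=\sup w>0$. For $k\ge m/2$ define
\[
U_k=\{w>k\},\qquad N(k,R)=\bigl|\{z\in Q_R:\ D(z,U_k)<1\}\bigr| .
\]

\emph{Step 1: an upper bound for the energy.} Let $R\ge1$. Use \eqref{eq:energy} with $F(w)=\frac12(w-k)_+^2$ and a cutoff $\eta$ equal to $1$ on $Q_{2R}$, supported in $Q_{3R}$, with $|Y\eta|+|\partial_t\eta|\le C/R$. This gives
\begin{equation}\label{eq:upper}
\iint_{Q_{2R}\cap U_k}\mathcal E\le\frac CR\iint_{Q_{3R}\cap U_k}(1+|\sigma|)\le\frac CRN(k,4R).
\end{equation}
For the second inequality, write the middle integral by Fubini's theorem as a constant times
\[
\int\Bigl(\iint_{Q_1(z)\cap Q_{3R}\cap U_k}(1+|\sigma|)\Bigr)dz .
\]
The inner integral is bounded by \eqref{eq:unif}, and it vanishes unless $z$ is counted in $N(k,4R)$.

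\emph{Step 2: a lower bound for the energy.} We have $d(e,g^l)=l^{1/s}d(e,g)$, so
\begin{equation}\label{eq:average}
\sum_{i=0}^{l-1}w(yg^i,t)=u(yg^l,t)-u(y,t)\le C(1+l^{1/s}).
\end{equation}
Since $s\ge2$, we can fix $l$ for which the right-hand side is at most $lm/4$. Thus there is $L_1$ such that every ball $B(y,L_1)$ contains, at every time $t$, a point $y'$ with $w(y',t)\le m/4$. Put $L=L_1+2$.

Let $\eps>0$ and suppose that $D(z,U_{k+\eps})<1$. Choose $(y,t)\in U_{k+\eps}\cap Q_1(z)$ and a corresponding $y'$. By uniform continuity there is $\varrho\in(0,1)$, independent of $z$ and $k$, such that
\[
w>k+\eps/2\ \text{ on }Q_\varrho(y,t),\qquad w<m/2\le k\ \text{ on }Q_\varrho(y',t).
\]
Apply the Poincar\'e inequality to $(w-k)_+$ on $B(y,L_1+1)$ at times within $\varrho^2$ of $t$. We get $\iint_{Q_L(z)\cap U_k}|Yw|\ge c(\eps)>0$. By H\"older's inequality, \eqref{eq:mono} and \eqref{eq:unif}, it follows that
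\begin{equation}\label{eq:lower}
\iint_{Q_L(z)\cap U_k}\mathcal E\ge c'(\eps)>0 .
\end{equation}

\emph{Step 3: iteration.} Let $R\ge L$. Integrate \eqref{eq:lower} over the points $z$ counted in $N(k+\eps,R)$ and use \eqref{eq:upper}. We obtain
\begin{equation}\label{eq:count}
N(k+\eps,R)\le\frac{C_\eps}RN(k,4R).
\end{equation}
Take $J=\mathsf Q+3$ and $\eps=m/(4J)$, and apply \eqref{eq:count} $J$ times:
\[
N(3m/4,R)\le CR^{-J}N(m/2,4^JR)\le CR^{-J}|Q_{4^JR}|\le C'/R .
\]
But $N(3m/4,R)$ is non-decreasing in $R$ and positive for large $R$. This contradiction shows that $w\le0$.

The same holds for $g^{-1}$, so $u$ is invariant under $\exp V_s$. It descends to a solution on the Carnot group $\G/\exp V_s$, which has step $s-1$. Balls project onto balls, so the hypothesis is inherited and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L2}]
For $s=1$ the statement follows from the definition of $\alpha_*$. For $s\ge2$ we repeat the preceding argument with a weight, using balls in place of cylinders. Define $w,\sigma,\mathcal E,U_k$ as before.

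A geodesic from $y$ to $yg^l$ projects under $\pi$ to a closed curve. We may therefore subtract the constant vector $Yu(y)$ when integrating $Yu$ along it, which gives
\[
|u(yg^l)-u(y)|\le C(1+l^{1/s})^{1+\alpha}.
\]
So $w$ is bounded. Since $1+\alpha<2\le s$, the right-hand side is $o(l)$, and this replaces \eqref{eq:average}. By hypothesis $Yw$ is bounded, so $w$ is Lipschitz.

Put $W=(1+|Yu|)^{p-2}$. Its values at points a bounded distance apart are comparable, and $W\le C(1+d(e,\cdot))^p$. Since $Yw$ is bounded, \eqref{eq:A} gives
\[
|\sigma|\le CW,\qquad\mathcal E\ge cW|Yw|^{\max\{p,2\}}.
\]
Let $N(k,R)$ now be the integral of $W$ over $\{y\in B_R:d(y,U_k)<1\}$. There is no time derivative in Step 1, so
\[
\int_{B_{2R}\cap U_k}\mathcal E\le\frac CR\int_{B_{3R}\cap U_k}|\sigma|\le\frac CRN(k,4R).
\]
If $d(y,U_{k+\eps})<1$, Step 2 gives $\int_{B(y,L)\cap U_k}|Yw|\ge c(\eps)$, and hence $\int_{B(y,L)\cap U_k}\mathcal E\ge c'(\eps)W(y)$. Thus \eqref{eq:count} holds. Since $N(k,R)\le CR^{\mathsf Q+p}$, Step 3 applies with an integer $J>\mathsf Q+p$. So $u$ descends to $\G/\exp V_s$, where it satisfies the same hypothesis.
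\end{proof}

\section{Gradient estimates}

We can now state the main results. In both theorems $K\subset M$ is compact, and the constants depend on $K$, $X$, $\mu$ and $p$. On a Carnot group, translations and dilations allow one to take $K=\G$ and $\rho_0=\infty$.

\begin{theorem}\label{thm:A}
Let $1<p<\infty$. There are $C,\rho_0>0$ and $\alpha\in(0,1)$ with the following property. Let $z_0\in K\times\R$ and $\rho\le\rho_0$, and let $u$ be a solution in $Q_\rho(z_0)$ with $\osc u\le\rho$. Then $u$ and $Xu$ have continuous representatives, and for $z,z'\in Q_{\rho/2}(z_0)$
\[
|u(z)-u(z')|\le CD(z,z'),\qquad|Xu(z)|\le C,
\]
\[
|Xu(z)-Xu(z')|\le C\Bigl(\frac{D(z,z')}\rho\Bigr)^\alpha .
\]
\end{theorem}

By Remark \ref{rem:scaling} with $\delta=1$, it follows that every solution has a locally H\"older continuous horizontal gradient, and that \eqref{eq:intro} holds for $x\in K$ and $\rho\le\rho_0$.

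\begin{theorem}\label{thm:B}
Let $1<p<\infty$ and $0<\alpha<\alpha_*(n,p)$. There are $C,\rho_0>0$, depending also on $\alpha$, such that if $x_0\in K$, $\rho\le\rho_0$ and $u$ is $p$-harmonic in $B(x_0,\rho)$, then
\[
|Xu(x)-Xu(x')|\le\frac C\rho\Bigl(\frac{d(x,x')}\rho\Bigr)^\alpha\osc_{B(x_0,\rho)}u,\qquad x,x'\in B(x_0,\rho/2).
\]
On every Carnot group of rank $n$, this estimate fails if $\alpha_*(n,p)<\alpha\le1$.
\end{theorem}

In the proofs the vector fields are free, as explained in Section \ref{sec:lift}. We first study solutions close to a non-constant affine function, where the equation is not degenerate.

\subsection{Perturbations of affine solutions}

Let $\Phi(t)=\int_0^t(1+\tau)^{p-2}\tau\,d\tau$. This function is convex, and $\Phi(t)\asymp t\Phi'(t)=(1+t)^{p-2}t^2$. Fix $\gamma\in(0,1)$. We say that a solution $u$ is \emph{$\eps$-flat at $(z,r)$ with slope $\xi$}, where $z=(x,t)$, if $v=u_{z,r}$ is defined in $Q_1$ and
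\[
r^\gamma\le\eps,\qquad\osc_{Q_1}(v-\ell_\xi)\le1,\qquad\fint_{Q_1}\Phi(|X^{x,r}v-\xi|)\le\eps^2 .
\]

\begin{lemma}\label{lem:step}
Let $\xi_0\ne0$. There are $\theta,C_1,\eps_0>0$, with $\theta^\gamma\le1/2$, such that the following holds. If $\eps\le\eps_0$, $|\xi-\xi_0|\le\eps_0$, and $u$ is $\eps$-flat at $(z,r)$ with slope $\xi$, then $u$ is $\theta^\gamma\eps$-flat at $(z,\theta r)$ with a slope $\xi'$ satisfying $|\xi'-\xi|\le C_1\eps$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\xi_0$, but not on $\theta$.

\emph{Step 1: an energy inequality.} Let $v$ solve \eqref{eq:rescaled} in $Q_2$ for a structure of small size $r$. Let $|\xi-\xi_0|\le|\xi_0|/2$, and suppose that $w=v-c-\ell_\xi$ satisfies $|w|\le1$. We claim that
\begin{equation}\label{eq:cacc2}
\iint_{Q_1}\Phi(|Xv-\xi|)\le C\iint_{Q_2}\Phi(|w|)+Cr^2 .
\end{equation}
Put $\sigma=A(Xv)-A(\xi)$ and $a=|Xv-\xi|$. By \eqref{eq:A}, $|\sigma|\le C\Phi'(a)$ and $\langle\sigma,Xv-\xi\rangle\ge\Phi(a)/C$. By \eqref{eq:approx},
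\begin{equation}\label{eq:w}
Xw=Xv-\xi+O(r),\qquad\partial_tw=\dive_X\sigma+\langle b,\sigma\rangle+O(r).
\end{equation}
Let $m=\max\{p,2\}$ and let $\zeta$ be a cutoff for $Q_1$ in $Q_2$. Then \eqref{eq:energy} with $F(w)=w^2/2$ and $\eta=\zeta^m$ gives
\[
\iint\zeta^m\Phi(a)\le C\iint_{Q_2}\bigl(\zeta^{m-1}\Phi'(a)(|w|+r)+w^2+r^2\bigr).
\]
For $t\ge0$ and $0<\delta<1$ one has
\[
\zeta^{m-1}\Phi'(a)t\le C\delta\zeta^m\Phi(a)+C_\delta\Phi(t).
\]
This is clear if $t\le\delta\zeta a$. Otherwise it follows from $\Phi'(\lambda t)\le\lambda^{m-1}\Phi'(t)$ for $\lambda\ge1$. We take $t=|w|+r$, absorb the first term, and use $\Phi(t)\asymp t^2$ for $t\le2$. This proves \eqref{eq:cacc2}.

\emph{Step 2: linearization.} It suffices to find $\theta$ and $C_1$ such that every sequence $u_j$ of $\eps_j$-flat solutions, with $\eps_j\to0$ and slopes $\xi_j\to\xi_0$, has a subsequence satisfying the conclusion. Let $v_j$ be the rescaled solutions and $r_j$ the sizes. Note that $r_j\le\eps_j^{1/\gamma}=o(\eps_j)$. Fix a smooth probability density $\psi$ supported in $B_{1/2}$, and put
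\[
h_j=\frac{v_j-c_j-\ell_{\xi_j}}{\eps_j},\qquad g_j=\frac{X^jv_j-\xi_j}{\eps_j},\qquad\sigma_j=\frac{A(\xi_j+\eps_jg_j)-A(\xi_j)}{\eps_j}.
\]
Here $c_j$ is chosen so that $\iint_{Q_1}h_j\psi=0$.

The convex functions $\Phi_j(t)=\eps_j^{-2}\Phi(\eps_jt)\asymp(1+\eps_jt)^{p-2}t^2$ satisfy $\Phi_j(2t)\le C\Phi_j(t)$. We have
\[
\fint_{Q_1}\Phi_j(|g_j|)\le1,\qquad|\sigma_j|\le C(1+\eps_j|g_j|)^{p-2}|g_j| .
\]
Hence $g_j$ is bounded in $L^{\min\{2,p\}}(Q_1)$ and $\sigma_j$ is bounded in $L^{\min\{2,p'\}}(Q_1)$. By \eqref{eq:w}, with errors tending to zero uniformly,
\[
X^jh_j=g_j+o(1),\qquad\partial_th_j=\dive_{X^j}\sigma_j+\langle b^j,\sigma_j\rangle+o(1).
\]
The equation bounds $\int h_j\psi\,dy$ uniformly in time. The Poincar\'e inequality then gives $\|h_j\|_{L^1(Q_{1/2})}\le C$. By Lemma \ref{lem:moll}(ii), we may assume that $h_j\to h$ in $L^1_{\rm loc}(Q_{1/2})$.

Since $A$ is smooth near $\xi_0$, the difference $\sigma_j-DA(\xi_0)g_j$ tends to $0$ in measure, and hence in $L^1$. Therefore
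\[
\partial_th=\dive_Y\bigl(DA(\xi_0)Yh\bigr).
\]
The matrix $DA(\xi_0)$ is symmetric and positive definite. By H\"ormander's theorem \cite{Ho} and the closed graph theorem, $h$ is smooth and $\|h\|_{C^2(Q_{1/4})}\le C$. Put $\chi=Yh(e,0)$. Taylor's formula gives a constant $C_1$ such that, for every $\theta\le1/8$,
\begin{equation}\label{eq:taylor}
|\chi|\le C_1,\qquad|h-h(e,0)-\ell_\chi|\le C_1\theta^2\ \text{ on }Q_{2\theta}.
\end{equation}

We need two stronger forms of convergence. Write
\[
h_j-h=(h_j-S_\delta h_j)+(S_\delta h_j-S_\delta h)+(S_\delta h-h).
\]
Apply Lemma \ref{lem:moll}(i) with $\Psi=\Phi_j$ to the first term. The other two are uniformly small when $\delta$ is small and $j$ is large. Hence
\begin{equation}\label{eq:strong}
\iint_{Q_{1/4}}\Phi_j(|h_j-h|)\to0 .
\end{equation}
Moreover $|\eps_jh_j|\le1$ by flatness, so the solutions $v_j-c_j$ are uniformly bounded. They converge to $\ell_{\xi_0}$. By Proposition \ref{prop:compact}, $\eps_jh_j\to0$ uniformly on $Q_{1/4}$.

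\emph{Step 3: conclusion.} Put $\xi_j'=\xi_j+\eps_j\chi$. Up to an additive constant, the rescaling of $u_j$ at radius $\theta r_j$ equals $\ell_{\xi_j'}+w_j$, where
\[
w_j(y,t)=\theta^{-1}\eps_j\bigl(h_j-h(e,0)-\ell_\chi\bigr)(\delta_\theta y,\theta^2t).
\]
For fixed $\theta$, $w_j\to0$ uniformly on $Q_2$. This gives the oscillation condition at radius $\theta r_j$. By \eqref{eq:taylor} and \eqref{eq:strong},
\[
\limsup_j\eps_j^{-2}\iint_{Q_2}\Phi(|w_j|)\le C\theta^2 .
\]
By \eqref{eq:cacc2} and $r_j=o(\eps_j)$, the mean value in the definition of flatness at radius $\theta r_j$ is at most $C_2\theta^2\eps_j^2$ for large $j$. The constant $C_2$ depends neither on $\theta$ nor on the sequence. We choose $\theta$ so small that $C_2\theta^2\le\theta^{2\gamma}\le1/4$. Finally, $(\theta r_j)^\gamma\le\theta^\gamma\eps_j$.
\end{proof}

\begin{proposition}\label{prop:flat}
Let $\gamma\in(0,1)$ and $0<a\le b$. There are $\eps_1\in(0,1)$ and $\Lambda\ge2$ with the following property. Let $u$ be $\eps$-flat at $(z,r)$ with slope $\xi$, where $\eps\le\eps_1$ and $a\le|\xi|\le b$. Then there is $\xi_*$ with $|\xi_*|\le\Lambda$ such that, for all $\varrho\le r/2$,
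\begin{equation}\label{eq:decay}
\osc_{Q_\varrho(z)}u\le\Lambda\varrho,\qquad\fint_{Q_\varrho(z)}|Xu-\xi_*|\le\Lambda\eps\Bigl(\frac\varrho r\Bigr)^\gamma .
\end{equation}
\end{proposition}

\begin{proof}
Cover $\{a\le|\xi|\le b\}$ by finitely many balls $\{|\xi-\xi_0|<\eps_0(\xi_0)/2\}$. Take $\eps_1$ so small that $\eps_1\le\eps_0$ and $2C_1\eps_1\le\eps_0/2$ for each of them. Lemma \ref{lem:step} can then be iterated with a fixed $\xi_0$. It shows that $u$ is $\theta^{k\gamma}\eps$-flat at $(z,\theta^kr)$ with a slope $\xi_k$, where $|\xi_{k+1}-\xi_k|\le C_1\theta^{k\gamma}\eps$.

Let $\xi_*=\lim\xi_k$. Given $\varrho$, choose $k$ with $\theta^{k+1}r<2\varrho\le\theta^kr$. Then \eqref{eq:decay} follows from \eqref{eq:box}, doubling and Jensen's inequality.
\end{proof}

\subsection{Boundedness of the gradient}

The Liouville theorem enters through the next proposition. It is essential that $\Lambda$ does not depend on $L$.

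\begin{proposition}\label{prop:key}
Let $0<a\le b$. There is $\Lambda\ge2$ such that for every $L>0$ there are $R\ge2$ and $r_*>0$ with the following property. Let $r\le r_*$ and let $u$ be a solution in $Q_{2Rr}(z)$ such that
\[
ar\le\osc_{Q_r(z)}u\le br,\qquad\osc_{Q_r(z')}u\le Lr\quad\text{for all }z'\in Q_{Rr}(z).
\]
Then the conclusion of Proposition \ref{prop:flat} holds with $\gamma=1/2$ and $\eps=1$.
\end{proposition}

\begin{proof}
Take $\eps_1$ and $\Lambda$ from Proposition \ref{prop:flat}, for $\gamma=1/2$ and slopes with $a/2\le|\xi|\le b/2$. Suppose that for some $L$ there are counterexamples $u_j$ with $R=j$ and $r_j\le j^{-2}$. Let $v_j=(u_j)_{z_j,r_j}$.

By \eqref{eq:approx}, $\osc_{Q_{1/2}(z')}v_j\le L$ for all $z'$ in a given bounded subset of $\G\times\R$, once $j$ is large. After subtracting constants, Proposition \ref{prop:compact} gives a limit which satisfies the hypothesis of Theorem \ref{thm:L1}. This limit is therefore $c+\ell_\xi$. The convergence is then locally uniform, and $X^jv_j\to\xi$ in $L^p_{\rm loc}$.

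Since $\osc_{Q_1}\ell_\xi=2|\xi|$, the first hypothesis and \eqref{eq:approx} give $a\le2|\xi|\le b$. For large $j$, $u_j$ is $\eps_1$-flat at $(z_j,r_j)$ with slope $\xi$. Proposition \ref{prop:flat} gives a contradiction.
\end{proof}

\begin{proposition}\label{prop:lip}
There is $L_0\ge1$ such that, for small $\rho$, every solution in $Q_\rho(z_0)$ with $\osc u\le\rho$ satisfies
\[
\osc_{Q_r(z)}u\le L_0r\qquad\text{for all }z\in Q_{\rho/2}(z_0),\ r\le\rho/2 .
\]
In particular, $|Xu|\le L_0$ almost everywhere in $Q_{\rho/2}(z_0)$.
\end{proposition}

\begin{proof}
Take $\Lambda$ from Proposition \ref{prop:key} with $a=1$ and $b=2$. Then take $R$ and $r_*$ for $L=2\Lambda$. Put $r_k=2^{-k}\rho/(3R)$, and assume $r_0\le r_*$. Suppose first that $\osc_{Q_\rho(z_0)}u\le r_0$. We prove by induction that
\begin{equation}\label{eq:ind}
\osc_{Q_{r_k}(z)}u\le\Lambda r_k\qquad\text{for all }z\in\Omega_k:=Q_{2Rr_k}(z_0).
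\end{equation}

This is clear for $k=0$. Assume it for all indices up to $k$, and let $z\in\Omega_{k+1}$. We may suppose that $\osc_{Q_{r_{k+1}}(z)}u>r_{k+1}$. Let $j$ be the first index with $\osc_{Q_{r_j}(z)}u>r_j$. Then $1\le j\le k+1$ and
\[
r_j<\osc_{Q_{r_j}(z)}u\le r_{j-1}=2r_j .
\]
If $j=k+1$ we are done, since $\Lambda\ge2$. Otherwise, note that $Q_{2Rr_j}(z)\subset\Omega_{j-1}$. The induction hypothesis gives
\[
\osc_{Q_{r_j}(z')}u\le\Lambda r_{j-1}=Lr_j\qquad\text{for all }z'\in Q_{Rr_j}(z).
\]
Proposition \ref{prop:key} applies at $(z,r_j)$ and yields $\osc_{Q_{r_{k+1}}(z)}u\le\Lambda r_{k+1}$. This proves \eqref{eq:ind}. In particular, $\osc_{Q_r(z_0)}u\le2\Lambda r$ for all $r\le r_0$.

In general, apply this result at each $z\in Q_{\rho/2}(z_0)$ to the function $u^\lambda$ of Remark \ref{rem:scaling}, with $\delta=1/(3R)$. Since $\lambda\asymp1$, we obtain the assertion for $r\le c\rho$. For larger $r$ it is trivial.
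\end{proof}

\subsection{H\"older continuity of the gradient}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The first two estimates follow from Proposition \ref{prop:lip}. For the third, we show that if $\osc_{Q_\rho(z)}u\le\rho$, then there is $\xi_z$ with
\begin{equation}\label{eq:camp}
\fint_{Q_r(z)}|Xu-\xi_z|\le C(r/\rho)^\alpha\qquad\text{for all }r\le\rho/2 .
\end{equation}
This suffices. Indeed, by Remark \ref{rem:scaling} a similar bound then holds at all points of $Q_{\rho/2}(z_0)$. Comparing the cylinders of radius $2D(z,z')$ about two nearby points gives $|\xi_z-\xi_{z'}|\le C(D(z,z')/\rho)^\alpha$, and $\xi_z=Xu(z)$ almost everywhere.

Let $c_p=2^{-p}$. For cylinders centered at $z$ we have $Q^{2^{-k}}_{c_p^kr}\subset Q_r$ and $Q_{c_p^kr}\subset Q_r^{2^{-k}}$. Take $R$ from Proposition \ref{prop:key} with $a=c_p/2$ and $b=L=L_0$, and put $\theta=c_p/(2R)$. We claim that one of the following holds:
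\begin{itemize}
\item[(a)] $\osc u\le\theta\rho/2$ on $Q^{1/2}_{\theta\rho}(z)$;
\item[(b)] there is $\xi_*$ with $|\xi_*|\le C$ and $\fint_{Q_r(z)}|Xu-\xi_*|\le C(r/\rho)^{1/2}$ for all $r\le\rho/2$.
\end{itemize}
Indeed, let $r_1=\rho/(2R)$. If $\osc_{Q_{r_1}(z)}u\le ar_1$, then (a) holds. Otherwise Proposition \ref{prop:lip} shows that Proposition \ref{prop:key} applies at $(z,r_1)$. This gives (b) for $r\le r_1/2$, and the gradient bound gives it for the remaining radii.

Alternative (a) says that $u^{1/2}$ satisfies our hypothesis at radius $\theta\rho$. We can thus apply the claim successively to $u^{2^{-k}}$ at radius $\theta^k\rho$. Let $k_0\le\infty$ be the first index at which (a) fails. By Proposition \ref{prop:lip},
\begin{equation}\label{eq:deg}
|Xu|\le L_02^{-k}\quad\text{on }Q_{(c_p\theta)^k\rho/2}(z),\qquad k\le k_0 .
\end{equation}
If $k_0=\infty$, put $\xi_z=0$. Otherwise put $\xi_z=2^{-k_0}\xi_*$, with $\xi_*$ given by (b) at stage $k_0$. In that case (b), the inclusions above and doubling give a constant $C_3\ge1$ such that
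\begin{equation}\label{eq:nondeg}
\fint_{Q_r(z)}|Xu-\xi_z|\le C_3^{k_0+1}(r/\rho)^{1/2},\qquad r\le(c_p\theta)^{k_0}\rho/2 .
\end{equation}

Fix $\tau\le c_p\theta$ with $C_3\tau^{1/4}\le1$. Given $r\le\rho/2$, choose $k$ with $\tau^{k+1}\rho<2r\le\tau^k\rho$. If $k\le k_0$, the left-hand side of \eqref{eq:camp} is at most $C2^{-k}$ by \eqref{eq:deg}. If $k>k_0$, it is at most $(r/\rho)^{1/4}$ by \eqref{eq:nondeg}. So \eqref{eq:camp} holds for any $\alpha\le1/4$ with $\tau^\alpha\ge1/2$.
\end{proof}

\subsection{The optimal exponent}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Theorem \ref{thm:A}, $Xu$ is continuous. Let $\mathrm o(x,r)$ be the diameter of the set $Xu(B(x,r))$. We claim that there are $R\ge2$ and $r_*>0$ with the following property. Suppose that $r\le r_*$, $N\ge1$, $u$ is $p$-harmonic with $|Xu|\le1$ in $B(x,2Rr)$, and
\begin{equation}\label{eq:hyp}
\mathrm o(x',\varrho)\le N\varrho^\alpha\qquad\text{for all }x'\in B(x,Rr),\ \varrho\in[r,Rr].
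\end{equation}
Then $\mathrm o(x,r)\le\frac12Nr^\alpha$.

Suppose that $u_j$ are counterexamples with $R=j$ and $r_j\le j^{-2}$. Put $\eta_j=N_jr_j^\alpha$ and $\xi_j=Xu_j(x_j)$. Recall that constant multiples of $p$-harmonic functions are $p$-harmonic. After passing to a subsequence there are two cases.

\emph{Case 1: $|\xi_j|/\eta_j$ is bounded.} Let $v_j$ be the rescaling of $(u_j-u_j(x_j))/\eta_j$ at $(x_j,r_j)$. By \eqref{eq:hyp}, $v_j$ and $X^jv_j$ are locally uniformly bounded. By Theorem \ref{thm:A}, the $X^jv_j$ are locally uniformly H\"older continuous for the rescaled distances. By \eqref{eq:approx} and Proposition \ref{prop:compact}, along a subsequence $X^jv_j\to Yv$ locally uniformly, where $v$ is $p$-harmonic on $\G$. From \eqref{eq:hyp} we get $|Yv(y)-Yv(y')|\le(1+d(y,y'))^\alpha$. Theorem \ref{thm:L2} shows that $Yv$ is constant. Thus $\mathrm o(x_j,r_j)/\eta_j\to0$, a contradiction.

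\emph{Case 2: $|\xi_j|/\eta_j\to\infty$.} Fix $\gamma\in(\alpha,1)$ and $S\ge4$, and put $\eps_j=C_4S^\alpha\eta_j/|\xi_j|$, where $C_4\ge1$ is a large constant depending on $p$. Then $\eps_j\to0$. Let $x\in B(x_j,r_j)$ and let $j$ be large. By \eqref{eq:hyp},
\[
|Xu_j-\xi_j|\le(2S)^\alpha\eta_j\quad\text{on }B(x,2Sr_j).
\]
Moreover $(Sr_j)^\gamma\le\eps_j$, because $N_j\ge1\ge|\xi_j|$. Hence $u_j/|\xi_j|$ is $\eps_j$-flat at $(x,Sr_j)$ with slope $\xi_j/|\xi_j|$; the oscillation condition follows by integrating the gradient bound and using \eqref{eq:approx}.

Apply Proposition \ref{prop:flat} with $a=b=1$ and $\varrho=2r_j$. Since the gradient is continuous, $\xi_*$ is its value at $x$, and we get
\[
\fint_{B(x,2r_j)}|Xu_j-Xu_j(x)|\le CS^{\alpha-\gamma}\eta_j .
\]
The ball $B(x,2r_j)$ contains $B(x_j,r_j)$, so doubling gives $\mathrm o(x_j,r_j)\le CS^{\alpha-\gamma}\eta_j$, with $C$ independent of $S$. For large $S$ this is a contradiction, and the claim is proved.

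Now suppose that $|Xu|\le1$ in a small ball $B(x_0,\rho)$. Put $r_k=2^{-k}\rho/(3R)$ and $N=2r_0^{-\alpha}$. We have
\[
\mathrm o(x,\varrho)\le N\varrho^\alpha\qquad\text{for all }x\in B(x_0,2Rr_k),\ \varrho\in[r_k,Rr_0].
\]
This is trivial for $k=0$, and it passes from $k$ to $k+1$ by the claim with $r=r_k$, since $\frac12r_k^\alpha\le r_{k+1}^\alpha$. So $\mathrm o(x_0,\varrho)\le C(\varrho/\rho)^\alpha$ for all $\varrho\le\rho$. The theorem follows by applying this about each point of $B(x_0,\rho/2)$, after normalizing $u$ by means of \eqref{eq:intro}.

Finally, let $\alpha_*<\alpha'<\alpha\le1$. There is a non-affine $p$-harmonic function $v$ on $\R^n$ which is $O(|y|^{1+\alpha'})$. On a Carnot group of rank $n$, $v\circ\pi$ is $p$-harmonic. If the estimate held with exponent $\alpha$, it would hold for all $\rho$ by dilation. Letting $\rho\to\infty$ would show that $\nabla v$ is constant.
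\end{proof}

\section{Applications}

\subsection{Cheng--Yau estimate}

\begin{corollary}
Let $K\subset M$ be compact. There are $C,\rho_0>0$ such that every positive $p$-harmonic function in $B(x,\rho)$, with $x\in K$ and $\rho\le\rho_0$, satisfies $|\nabla_\Ho\log u|(x)\le C/\rho$. On a Carnot group this holds for all $x$ and $\rho$.
\end{corollary}

\begin{proof}
By (H1), $\osc_{B(x,c\rho)}u\le Cu(x)$. Apply \eqref{eq:intro} and let $\tau\to\infty$.
\end{proof}

\subsection{Optimal regularity in rank two}

The exponent below is the planar regularity exponent of Iwaniec and Manfredi \cite{IM}. We need its Liouville form, which we obtain by applying their hodograph method at infinity.

\begin{proposition}
We have
\[
\alpha_*(2,p)=\min\Bigl\{1,\frac{p+\sqrt{p^2+12p-12}}{6(p-1)}\Bigr\}.
\]
\end{proposition}

\begin{proof}
For $\nu\ge0$ let $m(\nu)$ be the larger root of $m^2+(p-2)m=(p-1)\nu^2$. This function is increasing, $m(1)=1$, and the fraction in the statement equals $1/(m(2)-1)$. There is a non-affine $p$-harmonic function on $\R^2$ which is homogeneous of degree $1+1/(m(2)-1)$; see \cite{IM}. This gives the upper bound.

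Conversely, let $u$ be non-affine, $p$-harmonic and $O(|y|^{1+\alpha})$, so that $\nabla u=O(|y|^\alpha)$. The complex gradient of $u$ is quasiregular, and $u$ is analytic where $\nabla u\ne0$ (see \cite{IM}). By Sto\"ilow's theorem, the complex gradient is an entire function composed with a quasiconformal homeomorphism of the plane. This homeomorphism and its inverse grow at most polynomially, so the entire function is a polynomial, of some degree $N\ge1$. Hence $\xi=\nabla u(y)$ is an $N$-fold covering of a set $\{|\xi|>\varrho_0\}$ by a connected neighborhood of infinity, and $|y|\le C|\xi|^C$ there.

The Hessian is invertible in this region. Otherwise it would vanish at some point, by the equation. The first nonlinear Taylor term at that point would have degree at least $3$ and would solve a constant coefficient elliptic equation, so $\nabla u$ would not be locally injective.

The Legendre transform $\phi=\langle y,\xi\rangle-u$ is therefore smooth on the $N$-fold cover, and $\nabla\phi=y$. In polar coordinates $\xi=\varrho e^{i\vartheta}$ it satisfies
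\[
\phi_{\varrho\varrho}+(p-1)\bigl(\varrho^{-1}\phi_\varrho+\varrho^{-2}\phi_{\vartheta\vartheta}\bigr)=0 .
\]
Expand $\phi$ in a Fourier series in $\vartheta$. By polynomial growth, $\phi$ is the sum of a function with bounded gradient at infinity and of finitely many terms $a_\nu\varrho^{m(\nu)}\cos(\nu\vartheta-\vartheta_\nu)$, with $\nu\in\frac1N\mathbb Z$ and $\nu>1$. As $\nabla\phi$ is unbounded, there is a largest such $\nu$ with $a_\nu\ne0$, and its term dominates the gradient.

For large $\varrho$, the curve $\vartheta\mapsto\nabla\phi$, $0\le\vartheta\le2\pi N$, thus has winding number $N(1-\nu)$. It is a simple closed curve, so $\nu=1+1/N\le2$. Since $|y|\asymp|\nabla u|^{m(\nu)-1}$, we conclude that $\alpha\ge1/(m(2)-1)$.
\end{proof}

With Theorem \ref{thm:B}, this gives the rank two result stated in the introduction.

\subsection{Gradient bounds for the nonlinear heat flow}

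In this subsection $M$ is compact or is a Carnot group, and $u$ is a bounded solution on $M\times(0,\infty)$. The main example is the gradient flow of $\frac1p\int|\nabla_\Ho f|^pd\mu$ started at $f\in L^2\cap L^\infty$, for which $\|u\|_\infty\le\|f\|_\infty$.

\subsubsection{Global regularization estimates}

\begin{corollary}
Let $\omega=\osc u$. For all $t>0$,
\[
\|\nabla_\Ho u(t)\|_\infty\le C\bigl(\omega^{2/p}t^{-1/p}+\omega\bigr).
\]
On a Carnot group the last term can be omitted.
\end{corollary}

\begin{proof}
Apply \eqref{eq:intro} with $\tau=t$ and $\rho=\rho_0$. On a Carnot group, let $\rho\to\infty$.
\end{proof}

For $p=2$ and small $t$ this is the weak Bakry--\'Emery estimate recalled in the introduction.

\subsubsection{Bakry--\'Emery type estimates}

\begin{theorem}
Suppose that $u(t)\to f$ in $L^1_{\rm loc}$ as $t\to0$, where $f$ is bounded and Lipschitz. There is a constant $C$, depending only on the structure and on $p$, such that for all $t>0$
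\[
\|\nabla_\Ho u(t)\|_\infty\le C\|\nabla_\Ho f\|_\infty .
\]
\end{theorem}

\begin{proof}
By intrinsic scaling it suffices to bound $|\nabla_\Ho u|$ when $f$ is $1$-Lipschitz. Let $m(t)=\sup_{M\times(0,t)}|u-f|$. We first show that $m(t)\le C\sqrt t$.

Fix $t$ with $m(t)>0$. If $M$ is compact, \eqref{eq:energy} with $\eta=1$, written with respect to $\mu$, gives $\min f\le u\le\max f$. So $m(t)\le\operatorname{diam}M$. On a Carnot group we may assume that $m(t)=1$, by dilation. Put $r=c\,m(t)$, where $c\le1/6$ is a small constant.

For $x\in M$, let $v$ be the rescaling at $((x,0),r)$ of the lift of $u-f(x)$. On $B_1\times(0,T)$, where $T=t/r^2$, we have $|v|\le2+1/c$. The initial values of $v$ are bounded by $2$ on $B_1$. For levels $k\ge2$ there is thus no initial term in \eqref{eq:energy}. The proof of Lemma \ref{lem:DG} therefore applies to $\pm v$ on $B_1\times(0,T)$, with cutoffs independent of time and with $a_0\le|B_1|T$.

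It gives a constant $T_0>0$ such that, if $T\le T_0$, then $|v|\le3$ on $B_{1/2}\times(0,T)$. In that case $|u-f|\le5r<m(t)$ near every point $x$ up to time $t$, which is impossible. Hence $T>T_0$, that is, $m(t)\le C\sqrt t$.

With $\rho=\min\{\sqrt t,\rho_0\}$ we obtain $\osc_{Q_\rho(x,t)}u\le2\rho+2m(2t)\le C\rho$. The result follows from \eqref{eq:intro} with $\tau=\rho^2$.
\end{proof}

\section{Beyond the present setting}

Our constants come from compactness arguments. They are locally uniform, but, unlike those obtained from curvature dimension inequalities in \cite{BG,BY}, they are not expressed in terms of curvature and torsion. Theorem \ref{thm:B} does not address the endpoint $\alpha=\alpha_*(n,p)$. Finally, the Liouville theorems use truncations of a scalar function, so the proofs do not cover $p$-Laplace systems.

\end{document}
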